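\documentclass[11pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\Z}{\mathbf Z}\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}\newcommand{\C}{\mathbf C}
\newcommand{\cS}{\mathcal S}\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}\newcommand{\sB}{\mathscr B}
\newcommand{\sC}{\mathscr C}\newcommand{\sG}{\mathscr G}
\newcommand{\bA}{\mathbb A}\newcommand{\bG}{\mathbb G}
\newcommand{\sfA}{\mathsf A}\newcommand{\sfE}{\mathsf E}
\newcommand{\sfM}{\mathsf M}\newcommand{\sfN}{\mathsf N}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}
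\newcommand{\fm}{\mathfrak m}\newcommand{\KHI}{\mathit{KHI}}
\newcommand{\wt}{\widetilde}\newcommand{\wh}{\widehat}
\newcommand{\ep}{\varepsilon}

\title{An Alexander grading on equivariant\\ singular instanton homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the equivariant singular instanton complex of a knot, with local coefficients in characteristic zero, carries a connection over an explicit vector field on its coefficient ring. Near a zero of the vector field, this makes it an Alexander-graded complex over a power series ring in two variables, freely generated by sutured instanton knot homology. We use the grading to compute the equivariant homology of every torus knot. The answer is the staircase of knot Floer homology.
\end{abstract}

\tableofcontents

\section{Introduction}

Knot Floer homology \cite{OS1,Ras} associates to a knot a free complex over a polynomial ring in two variables. Much of its computability comes from the Alexander grading. Daemi and Scaduto \cite{DS1} used singular instantons to associate to a knot $K$ in an integer homology sphere $Y$ a free complex $\wh C(Y,K;\Delta)$ over a different ring in two variables, $\Z[T^{\pm1},x]$. In their introduction they predicted that this theory has an Alexander grading. The purpose of this paper is to construct such a grading in characteristic zero, and to use it to compute the theory for all torus knots.

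We work over $R=\C[T^{\pm1}]$, write $t=T^2$, and set the Chern--Simons variable $U$ of \cite{DS1} equal to $1$. Knots are oriented and based. Recall that the equivariant complex is formed from the $\cS$-complex $(\wt C,\wt d,\chi)$ of the knot:
\[
\wt C=C\oplus\chi C\oplus R\,\theta,\qquad \wh C=\wt C\otimes_RR[x],\qquad \wh d=-\wt d+x\chi .
\]
Here $C$ is generated by the irreducible critical points and $\theta$ is the reducible. The homology of $\wh C$ is denoted $\wh I(Y,K;\Delta)$.

\subsection*{Motivation}

Kronheimer and Mrowka grade their sutured group $\KHI(Y,K)$ by the generalized eigenspaces of the $\mu$-map of a capped Seifert surface \cite{KMsut,KMalex}. In the singular theory a Seifert surface has its boundary on the singular locus, and it does not give a cohomology class on the configuration space. It does give one on the infinite cyclic cover that defines the local coefficients, and the deck transformation changes this class by $x$. The associated operator therefore differentiates $T$. Because of bubbling along the knot, it also differentiates $x$. The vector field that results is
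\begin{equation}\label{xi}
\xi=x\,t\partial_t+2(t-t^{-1})\,\partial_x .
\end{equation}
It annihilates $x^2-4(t+t^{-1})$, which is a multiple of the point class by a relation of Kronheimer and Mrowka \cite{Kr}, \cite[\S2.3]{KMrel}.

\subsection*{A connection and a grading}

A \emph{connection over $\xi$} on an $R[x]$-module is a $\C$-linear map $\nabla$ satisfying $\nabla(fc)=f\nabla c+\xi(f)c$.

\begin{theorem}\label{thm:conn}
Let $K$ be a knot in an integer homology sphere $Y$. The complex $\wh C(Y,K;\Delta)$ has a connection $\nabla$ over $\xi$, of degree $2$ modulo $4$, which commutes with $\wh d$. The maps induced by homology concordances commute with $\nabla$ up to $R[x]$-linear chain homotopy.
\end{theorem}

The zeros of $\xi$ are the four points $x=0$, $T^4=1$. They are permuted transitively by a symmetry of $\wh C$. Put
\[
u_\pm=x\pm2(T-T^{-1}),\qquad w_\pm=x\pm2(T+T^{-1}).
\]
The completion of $R[x]$ at $x=0$, $T=1$ is $\cO=\C[\![u_+,u_-]\!]$, and
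\begin{equation}\label{euler}
\xi=(T+T^{-1})\,\sfE,\qquad \sfE=u_+\frac{\partial}{\partial u_+}-u_-\frac{\partial}{\partial u_-}.
\end{equation}
Thus $u_+$ and $u_-$ can play the roles of the two variables of knot Floer homology.

\begin{theorem}\label{thm:grading}
The $\Z/2$-graded complex $\wh C(Y,K;\Delta)\otimes_{R[x]}\cO$ is homotopy equivalent to a complex
\[
\sfM(Y,K)=\big(\KHI(Y,K)\otimes_\C\cO,\ \partial\big)
\]
whose differential vanishes modulo $(u_+,u_-)$ and preserves the Alexander grading. Here $\KHI(Y,K,j)$ has Alexander grading $j$, and $u_\pm$ has Alexander grading $\pm1$. The graded isomorphism class of $\sfM(Y,K)$ is an invariant of the knot. The map induced by a homology concordance is homotopic to one that preserves the grading.
\end{theorem}

For knots in $S^3$, the graded Euler characteristic of the generators is therefore the Alexander polynomial $\Delta_K$ \cite{KMalex,Lim}. Li's sutured group $\KHI^-$ \cite{Li} also has an Alexander grading, but it comes from a different construction, which we do not use.

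\subsection*{Torus knots}

Suppose that the symmetrized Alexander polynomial of $K$ has the form
\begin{equation}\label{alex}
\Delta_K(s)=\sum_{i=0}^{2k}(-1)^is^{n_i},\qquad n_0>n_1>\dots>n_{2k},
\end{equation}
as it does for a torus knot. Define integers $a_0>\dots>a_k=0$ and $0=b_0<\dots<b_k$ by
\begin{equation}\label{steps}
b_i-b_{i-1}=n_{2i-2}-n_{2i-1},\qquad a_{i-1}-a_i=n_{2i-1}-n_{2i}.
\end{equation}
Let $\fb_K(u,u')$ be the ideal generated by the monomials $u^{a_i}u'^{\,b_i}$. It is symmetric in $u$ and $u'$. Its minimal free resolution is the staircase complex, which for an $L$-space knot is the knot Floer complex \cite{OS2}.

\begin{theorem}\label{thm:torus}
Let $K$ be a positive torus knot or, more generally, any knot in $S^3$ whose irreducible homology $I_*(K;\C)$ is supported in odd degrees. Then $K$ is fibered, $\Delta_K$ has the form \eqref{alex}, and there is an isomorphism of $R[x]$-modules
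\[
\wh I(K;\Delta)\cong\fb_K(u_+,u_-)\cdot\fb_K(w_+,w_-)\subset R[x].
\]
The graded complex $\sfM(S^3,K)$ is the staircase resolving $\fb_K(u_+,u_-)$.
\end{theorem}

This determines the concordance ideals $J_i(K)\subset R$ of \cite[\S4.7, \S7.1]{DS1}. Let $\mathsf h(d)$ be the number of monomials of degree $d$ that lie outside $\fb_K$.

\begin{cor}\label{cor:J}
Let $K$ be as in Theorem \ref{thm:torus}, and put $n=-\sigma(K)/2$. Then $J_i(K)=0$ for $i>n$. For $i\leq n$,
\[
J_i(K)=(T^2-T^{-2})^{j}R,\qquad j=\min\{j\geq0\mid \mathsf h(n-i+j)\leq n-i\}.
\]
\end{cor}

For example, $T_{4,5}$ has $\fb_K=(u^6,u^3u',uu'^3,u'^6)$, and $J_4,\dots,J_0$ have exponents $6,5,3,1,0$.

In \cite{DS1} the module $\wh I(K;\Delta)$ and the ideals $J_i$ are computed for the trefoil, and the Fr\o yshov invariant $h$ is computed for some other torus knots. The sequel \cite{DS2} computes $I_*$ and $h$ for all torus knots, and determines the $\cS$-complex of any knot in $S^3$ once $T^4-1$ is inverted. Further computations, chiefly for two-bridge knots, appear in \cite{DS2,DISST}. The problem of computing the homology of general torus knots with local coefficients motivated \cite{KMrel}, which treats torus braids in $S^1\times S^2$. The groups $\KHI(T_{p,q})$ were already known \cite{LY}; Theorem \ref{thm:torus} supplies the differential. The computations in \cite{DS3} suggest that knots whose irreducible homology lies in one parity are related to $L$-space knots. Theorem \ref{thm:torus} shows that such knots have the fiberedness, the form of the Alexander polynomial and the staircase complex of an $L$-space knot.

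\subsection*{Further discussion}

The statement one would most like is that $\sfM(S^3,K)$ is the completed knot Floer complex for every $K$. This would imply Kronheimer and Mrowka's conjecture $\KHI\cong\wh{\mathit{HFK}}\otimes\C$ \cite{KMsut}, and we do not prove it. We also do not construct an integer Maslov grading, or treat all $L$-space knots. Characteristic zero is used in passing from the connection to the grading.

\medskip
\emph{Organization.} Section \ref{sec:heis} lifts the holonomies along the knot to a Heisenberg group. Section \ref{sec:conn} applies this to moduli spaces and proves Theorem \ref{thm:conn}. Section \ref{sec:khi} compares the connection with the grading on $\KHI$. Theorem \ref{thm:grading} is proved in Section \ref{sec:grading}, and the computations are in Section \ref{sec:comp}.

\section{Holonomy in a Heisenberg group}\label{sec:heis}

\subsection{Conventions}\label{sec:conv}

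Let $\sC$ be the affine space of singular connections on $(Y,K)$, and let $\sG$ be the gauge group modulo $\pm1$. Let $p\in K$ be the basepoint and $\Sigma$ a Seifert surface. Along $K$ the bundle splits as $L\oplus L^*$. We write $r(B)\in\R/\Z$ for the holonomy of $B\in\sC$ on $L$, with the sign for which the monopole number of a path is twice the change in $r$. A \emph{frame} is a unit vector in $L_p^{\otimes2}$. We write $\sB^*$ for the space of irreducible connections modulo gauge, and $\sB^{\rm fr}$ for the space of framed connections modulo gauge. These configuration spaces, and those used later, have homology of finite type.

For each critical point $\alpha$, fix a representative $B_\alpha$ and a real lift $r_\alpha$ of $r(B_\alpha)$, with $r_\theta=0$. Along a trajectory $A$ from $\alpha$ to $\beta$, the lift $r_\alpha$ continues to $r_\beta+l(A)$ for an integer $l(A)$. In the basis $T^{2r_\alpha}$ of the local system, $A$ has weight $t^{l(A)}$. So the complex is defined over $\C[t^{\pm1}]$, and until Section \ref{sec:grading} we work over this subring, still denoted $R$.

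A loop with instanton number $k$ and monopole charge $l$ has index $8k+4l$ \cite[\S2.5]{DS1}. Hence $\wh C$ is $\Z/8$-graded, with $t$ in degree $4$ and $x$ in degree $-2$. Multiplication by $e^{2\pi im/8}$ in degree $m$ commutes with $\wh d$ up to a scalar. It is semilinear for the automorphism
\begin{equation}\label{sym}
\varsigma:(T,x)\longmapsto(iT,-ix).
\end{equation}
This is the symmetry mentioned in the introduction.

\subsection{Classes from surfaces with boundary}\label{sec:slant}

A family of singular connections parametrized by a space $X$ has an adjoint orbifold bundle $\bG$, with a rational class $p_1(\bG)$. Let $F$ be an oriented surface whose boundary $\Gamma$ lies in the singular locus. Suppose that $\bG|_{X\times\Gamma}$ is given as the pull-back of a bundle on $X_0\times\Gamma$, where $X_0$ is rationally a point or a circle. Since $H^3$ and $H^4$ of $X_0\times\Gamma$ vanish, $p_1(\bG)$ has a preferred lift to $H^4(X\times(F,\Gamma);\Q)$. We put
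\[
\mu(F)=-\tfrac14\,p_1(\bG)/[F,\Gamma]\in H^2(X;\Q).
\]
This class is additive when surfaces are glued along boundary curves. For closed $F$ it is the usual class, and depends only on $[F]$.

A framed line bundle with connection on $K$ is determined by its holonomy. Taking $X_0$ to be the circle of holonomies, we obtain $\mu(\Sigma)\in H^2(\sB^{\rm fr};\Q)$.

\subsection{The bundle}

For a positive integer $N$, let $\cH=\Z\times S^1\times S^1$ with the product
\[
(l,z,w)(l',z',w')=(l+l',\,zz',\,ww'z'^{\,Nl}).
\]
Write $t=(1,1,1)$, and write $S^1_h$ and $S^1_c$ for the two circle factors. The circle $S^1_c$ is central. Put $\chi=[S^1_h]$ and $\kappa=N[S^1_c]$. The Pontryagin algebra of $\cH$ is
\begin{equation}\label{alg}
\bA=H_*(\cH;\C)=\C[t^{\pm1}]\otimes\Lambda(\chi,\kappa),\qquad t\chi t^{-1}=\chi+\kappa,\quad t\kappa=\kappa t .
\end{equation}
Taking a power of the central coordinate replaces $N$ by a multiple and does not change \eqref{alg}. We do this freely.

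Let $\cP_0\to\sC$ be the principal $\Z\times S^1$-bundle whose fiber at $B$ consists of a real lift of $r(B)$ and a frame. Structure groups act on the left.

\begin{lemma}\label{lem:bundle}
For some $N$ there is a $\sG$-equivariant principal $\cH$-bundle $\cP\to\sC$, with $\cP/S^1_c=\cP_0$, such that:
\begin{itemize}
\item[(i)] the stabilizer of $B_\theta$ acts through $S^1_h$ on the points of $\cP$ over $B_\theta$ with lift $r_\theta=0$;
\item[(ii)] the circle bundle $Q=\langle t\rangle\backslash\cP/\sG$ over $\sB^{\rm fr}$ has rational Euler class $\pm N\mu(\Sigma)$, with a universal sign.
\end{itemize}
\end{lemma}

\begin{proof}
Over $\sB^*$, the bundle $\cP_0$ is classified by a map $f:\sB^*\to S^1\times BS^1$. Let $\eta$ and $y$ generate $H^1$ and $H^2$ of the target. The space $B\cH$ is the homotopy fiber of
\[
N\eta y:S^1\times BS^1\to K(\Z,3).
\]
The restriction of $\bG$ to $\sB^*\times K$ is the pull-back by $f$ of $\R\oplus\mathbb K$, where $c_1(\mathbb K)=y\pm2\eta\times[K]^*$. Thus $\frac14p_1(\R\oplus\mathbb K)/[K]=\pm\eta y$. By Stokes' theorem, the cochain $\pm\frac14p_1(\bG)/[\Sigma]$ gives a rational null-homotopy of $f^*(\eta y)$. It is well defined up to adding a multiple of $f^*y$. For suitable $N$, its $N$-fold multiple is integral and so lifts $f$ to $B\cH$. This defines $\cP$ over the irreducibles.

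On framed connections, $f$ takes values in $S^1\times{\rm pt}$. There $\eta y$ has a unique null-homotopy, which corresponds to the subgroup $\langle t\rangle\subset\cH$. The Euler class of $Q$ is the difference of the two null-homotopies. This is $\pm N\mu(\Sigma)$ by the definition in \S\ref{sec:slant}.

The reducible locus is contractible, because $Y$ is a homology sphere. A punctured tubular neighborhood of it in the configuration space has the homotopy type of $BS^1$. Over this neighborhood, $\cP$ is therefore induced from the bundle of frames by a homomorphism $z\mapsto(0,z,z^j)$. Adding a multiple of $f^*y$ to the null-homotopy makes $j=0$. The bundle of frames extends over the reducibles, so $\cP$ extends as well, and (i) holds.
\end{proof}

Near each critical point, $\cP$ is induced from the bundle of frames by $S^1_h\subset\cH$. At $\theta$ this holds by construction, and elsewhere by local contractibility. Choose a connection on the circle bundle $\cP\to\cP_0$, invariant under $\cH$ and $\sG$, which is the product connection in these local models.

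A connection on $[a,b]\times Y$, put in temporal gauge, is a path in $\sC$. Lift this path to $\cP_0$ by keeping the frame constant and continuing the lift of $r$, and then lift it horizontally to $\cP$. We call the result \emph{transport}. It commutes with $\cH$ and is compatible with concatenation. Near a critical point it is just the holonomy along $\R\times\{p\}$ used in \cite[\S3.3.2]{DS1}. In particular, it has the same convergence properties on long necks.

\subsection{Straightening}

We need a chain-level map to $\bA$. A singular $k$-simplex in $\cH$ has the form $t^l\exp(\tau)$, where $\tau:\Delta^k\to\R^2=H_1(S^1_h\times S^1_c;\R)$. If $\tau_0,\dots,\tau_k$ are the images of the vertices, put
\[
\rho(t^l\exp\tau)=\frac{t^l}{k!}\,(\tau_1-\tau_0)\wedge\dots\wedge(\tau_k-\tau_0)\in\bA .
\]
This is the oriented volume of the affine simplex with the same vertices. Hence $\rho$ vanishes on boundaries and sends a cycle to its homology class. Multiplication in $\cH$ is affine in these coordinates, so $\rho$ takes the shuffle product of chains to the product in $\bA$. The same formula applies to $\cH/S^1_h$ and $\cH/\langle t\rangle$, whose homologies are the left modules $\bA/\bA\chi$ and $\bA/\bA(t-1)$. It is compatible with the action of $\cH$ on these spaces.

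\section{The connection}\label{sec:conn}

\subsection{Moduli spaces}

Fix a point $\tilde\alpha\in\cP$ over $(B_\alpha,r_\alpha)$ for each critical point. For $\alpha$ irreducible, let $\cM(\alpha,\beta)$ be the space of unparametrized trajectories from $\alpha$ to $\beta$. Let $\cM(\theta,\beta)$ be the space of unparametrized trajectories together with an identification of the incoming limit with $B_\theta$. This is a circle bundle over the usual moduli space. In all cases,
\[
\dim\cM(\alpha,\beta)\equiv{\rm gr}(\alpha)-{\rm gr}(\beta)-1\pmod4,\qquad{\rm gr}(\theta)=0 .
\]
Transport along $A$ takes $\tilde\alpha$ to $\Theta(A)\tilde\beta$. This defines $\Theta(A)\in\cH$ if $\beta$ is irreducible, and $\Theta(A)\in\cH/S^1_h$ if $\beta=\theta$. On $\cM(\theta,\beta)$ the map $\Theta$ is equivariant for the left action of $S^1_h$.

We use components of dimension at most $3$, and of dimension at most $2$ when $\beta=\theta$. The spaces $\cM(\theta,\theta)$ do not occur in this range. The analytic input consists of the following two standard statements.

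\medskip
\noindent\textbf{Breaking.} Apart from the ends described next, adding broken trajectories makes these spaces compact oriented topological manifolds with corners. The gluing parameter at $\theta$ is retained. Up to one overall sign,
\begin{equation}\label{faces}
\partial\cM(\alpha,\beta)=\bigcup_\gamma(-1)^{\dim\cM(\alpha,\gamma)}\,\cM(\alpha,\gamma)\times\cM(\gamma,\beta).
\end{equation}
See \cite[\S3]{KMyaft} and \cite[\S\S2.5, 2.7, 2.9]{DS1} for this setting, and \cite[\S4.4]{Don}, \cite[\S19]{KMmon} for unobstructed gluing. No smooth structure at the corners is needed. For $\gamma=\theta$, writing the face as a product requires an identification of the outgoing limit with $B_\theta$ over $\cM(\alpha,\theta)$. Only components of dimension $0$ and $1$ occur in such faces. We choose identifications on the former, and extend them from the boundary over the latter. Then $\Theta$ extends continuously, and $\Theta(A,A')=\Theta(A)\Theta(A')$ on every face.

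\medskip
\noindent\textbf{Bubbling.} A bubble uses at least $4$ units of index. So in our range it occurs only in the $3$-dimensional part of $\cM(\alpha,\alpha)$, with $\alpha$ irreducible. The limit is then the constant trajectory with one bubble on $\R\times K$, of charge $(k,l)=(0,1)$ or $(1,-1)$. On the local double cover, the bubble is the standard instanton centered on the fixed plane, with one of the two lifts of the involution. Taubes's gluing construction gives two ends $(0,\epsilon)\times Z_\pm$. Each $Z_\pm$ is a torus, fibered over the position $q\in K$ with fiber the circle of gluing parameters. See \cite[Ch.~7, 8]{DK}, and \cite{Kr}, \cite[\S3.3]{KMtait} for orbifold bubbles. We cut these ends off, which adds $Z_+$ and $Z_-$ to the boundary. We label them so that $l(A)=\pm1$ on $Z_\pm$.

\begin{lemma}\label{lem:bubble}
We have $\Theta_*[Z_\pm]=m_\pm t^{\pm1}\chi\kappa$, for constants $m_\pm$ that are independent of $(Y,K)$, of $\alpha$, and of all choices.
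\end{lemma}

\begin{proof}
A point of $Z_\pm$ gives a path from $B_\alpha$ to a gauge transform $g(B_\alpha)$. As $\sC$ is affine, the homotopy class of $\Theta|_{Z_\pm}$ depends only on the homotopy class of the family of gauge transformations $g$. By the gluing construction, we may take $g$ to be supported in a small ball around $q$. There it is a fixed model map to $SU(2)$, of degree $\pm1$ along $K$, conjugated by the gluing parameter.

The $S^1_h$-component of $\Theta$ is then $g(p)^{\pm2}$. It is constant on the fibers of $Z_\pm\to K$, because $g(p)$ is diagonal, and it has degree $\pm2$ on a section. So the degree of $\Theta$ on $Z_\pm$ is $\pm2$ times the degree of the $S^1_c$-component on one fiber. Take a fiber over a point $q$ far from $p$. By Lemma \ref{lem:bundle}(ii), the latter degree is $\pm N\mu(\Sigma)$ evaluated on the family swept out by these paths. The family is constant outside the ball, so the evaluation takes place on the model half-disk in which $\Sigma$ meets the ball.

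Finally, orientations for different homotopy classes of paths are compared by this same local operation of adding instantons and monopoles \cite[\S\S2--3]{KMyaft}. So the orientation of $Z_\pm$ is universal too.
\end{proof}

\subsection{A curved complex}

We choose fundamental chains as in Barraud and Cornea \cite{BC}. By induction on dimension, there are singular chains representing the relative fundamental classes of the compactified spaces, whose boundaries are the sums of shuffle products prescribed by \eqref{faces}, together with fundamental cycles of $Z_\pm$. Apply $\rho\circ\Theta_*$ to these chains and add the results. This gives elements
\[
e_{\alpha\beta}\in\bA\quad(\beta\neq\theta),\qquad e_{\alpha\theta}\in\bA/\bA\chi,\qquad e_{\theta\theta}=0.
\]
The element $e_{\theta\beta}$ has no term of degree $0$. Its term of degree $1$ is a sum of classes $\pm\chi t^l$ of $S^1_h$-orbits. Thus $\chi e_{\theta\beta}=0$, and the products $e_{\alpha\theta}e_{\theta\beta}$ are defined.

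Let $\ep$ be the operator that acts by $(-1)^k$ in degree $k$. Since $\rho$ is multiplicative and vanishes on boundaries, Lemma \ref{lem:bubble} gives
\begin{equation}\label{MC}
\sum_\gamma\ep(e_{\alpha\gamma})\,e_{\gamma\beta}=-\delta_{\alpha\beta}\,g\,\chi\kappa,\qquad g=g_+t+g_-t^{-1},
\end{equation}
with universal constants $g_\pm$. The dimensions considered suffice, because $\bA$ vanishes above degree $2$ and $\bA/\bA\chi$ vanishes above degree $1$. For $\alpha=\beta=\theta$, both sides have degree $2$ modulo $4$, and so both are zero.

Define a left $\bA$-module and an endomorphism of it by
\[
\sfN=\bigoplus_{\alpha\neq\theta}\bA\,\alpha\ \oplus\ (\bA/\bA\chi)\,\theta,\qquad D(a\alpha)=\sum_\beta\ep(a)\,e_{\alpha\beta}\,\beta .
\]
This is a finite model for the chains on the critical orbits, in the spirit of \cite{AB,ME}. The map $D$ commutes with $t$ and anticommutes with $\chi$ and $\kappa$. The element $g\chi\kappa$ is central, so \eqref{MC} says that
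\begin{equation}\label{curved}
D^2=g\,\kappa\chi .
\end{equation}

\begin{lemma}\label{lem:same}
The $\cS$-complex $(\sfN/\kappa\sfN,D,\chi)$ is isomorphic to $\wt C(Y,K;\Delta)$.
\end{lemma}

\begin{proof}
Modulo $\kappa$ we have
\[
D\alpha=d\alpha+\chi v\alpha+\delta_1(\alpha)\theta,\qquad D(\chi\alpha)=-\chi d\alpha,\qquad D\theta=\chi\delta_2(1).
\]
The maps $d,\delta_1,\delta_2$ are the counts of \cite{DS1}. The map $v$ records the real winding number of the holonomy $h$ along $1$-dimensional moduli spaces. In \cite[Appendix A]{DS1}, $h$ is replaced by a modified holonomy, which is homotopic to $h$ through maps that are multiplicative on broken trajectories. The modified holonomy is therefore $h\exp(2\pi i\varphi)$, where $\varphi$ is real, continuous and additive. The two versions of $v$ differ by the boundary values of $\varphi$. This difference is $d\mathsf k-\mathsf kd$, where $\mathsf k$ counts isolated trajectories with the extra weight $\pm\varphi$. The required isomorphism is $\alpha\mapsto\alpha\pm\chi\mathsf k\alpha$.
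\end{proof}

From now on $\wt C$ denotes this model. The elements $\alpha$, $\chi\alpha$, $\theta$ form a basis of $\sfN$ over $R\otimes\Lambda(\kappa)$. So we may write
\[
\sfN=\wt C\oplus\kappa\wt C,\qquad Dc=\wt dc+\kappa\,\sfA c\quad(c\in\wt C),
\]
where $\sfA$ is $R$-linear of degree $-2$. Let derivations act on coefficients in this basis. We keep the symbol $\chi$ for the $R$-linear operator on $\wt C$, and write $\chi\cdot{}$ for the action of $\chi\in\bA$. The relation $\chi t^n=t^n(\chi-n\kappa)$ gives
\begin{equation}\label{chi}
\chi\cdot c=\chi c-\kappa\,t\partial_tc\qquad(c\in\wt C).
\end{equation}

\begin{prop}\label{prop:A}
The operator $\sfA$ satisfies
\[
[\sfA,\chi]=[t\partial_t,\wt d\,],\qquad[\sfA,\wt d\,]=g\chi,\qquad g=2(t-t^{-1}).
\]
The connection $\nabla=\sfA+\xi$ commutes with $\wh d$.
\end{prop}

\begin{proof}
The first identity is the $\kappa$-component of $D(\chi\cdot c)+\chi\cdot Dc=0$, by \eqref{chi}. The second is the $\kappa$-component of \eqref{curved}. Put $\xi_g=x\,t\partial_t+g\partial_x$. Then
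\[
[\sfA+\xi_g,\,-\wt d+x\chi]=-g\chi+x[\sfA,\chi]-x[t\partial_t,\wt d\,]+g\chi=0 .
\]

It remains to find the universal polynomial $g$. Apply the construction to an unknot together with a split Hopf link carrying the arc $\omega$, which is the admissible link defining $I^\#$ of the unknot. We place the basepoint, the local system and $\Sigma$ on the unknot. There is no reducible. Bubbles on the Hopf link contribute nothing to \eqref{MC}, since the $S^1_h$-component of $\Theta$ is null-homotopic on the corresponding ends. So the same $g$ appears.

By \cite[\S8.3]{DS1}, the irreducible complex of this link has generators $\mathbf v_\pm$ and zero differential, and
\[
v(\mathbf v_+)=2\mathbf v_-,\qquad v(\mathbf v_-)=2(t+t^{-1}-2)\mathbf v_+ .
\]
The equivariant homology is thus $R[x]/(f)$, where $f=x^2-4(t+t^{-1}-2)$. The annihilator of a module with a connection over $\xi_g$ is preserved by $\xi_g$. Hence $f$ divides $\xi_g(f)=2xg-4x(t-t^{-1})$. The latter is linear in $x$, so it vanishes.
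\end{proof}

\begin{remark}
The sign of $g$ reflects the orientation convention in the formula just quoted. Reversing the orientations of moduli spaces with $l$ odd replaces $t$ by $-t$. By \eqref{sym}, this changes our formulas only by $x\mapsto ix$. $\diamond$
\end{remark}

\subsection{Concordances}

\begin{proof}[Proof of Theorem \ref{thm:conn}]
Proposition \ref{prop:A} gives the connection. Let $(W,S):(Y,K)\to(Y',K')$ be a homology concordance, with an arc joining the basepoints. Pull back $\cP$ and $\cP'$ to the space of connections on $W$. Holonomy along the arc identifies the frames, and integration of curvature over $S$ identifies the lifts of $r$. So $\cP$ and $\cP'$ differ by an equivariant circle bundle.

By the proof of Lemma \ref{lem:bundle}, the rational Borel class of this circle bundle is $\pm N\mu(\Sigma\cup S\cup-\Sigma')+jy$ for some $j$. The first term vanishes because $H_2(W)=0$. Restricting to the flat reducible and using Lemma \ref{lem:bundle}(i) gives $j=0$. Equivariant circle bundles are classified by their Borel classes \cite{LMS}. After increasing $N$, we may therefore identify the two pull-backs.

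Transport along the ends now defines $\Theta$ on the moduli spaces of $(W,S)$, with the same conventions at $\theta$ and $\theta'$ as before. Straightening gives elements $f_{\alpha\beta}$, and the unobstructed reducible gives $f_{\theta\theta'}=1$. There is no bubbling in the dimensions needed, which are at most $3$. The boundary formula reads
\begin{equation}\label{cobfaces}
\sum_\gamma e_{\alpha\gamma}f_{\gamma\beta}=\sum_{\gamma'}\ep(f_{\alpha\gamma'})\,e'_{\gamma'\beta}.
\end{equation}
Thus $a\alpha\mapsto\sum af_{\alpha\beta}\beta$ is an $\bA$-linear map that intertwines $D$ and $D'$. Write it as $\wt\lambda+\kappa\Psi_1$. As in Lemma \ref{lem:same}, $\wt\lambda$ is the morphism of \cite{DS1} up to homotopy. The $\kappa$-components of the commutation relations with $D$ and $\chi\cdot{}$ are
\[
\sfA'\wt\lambda-\wt\lambda\sfA=\Psi_1\wt d+\wt d'\Psi_1,\qquad[t\partial_t,\wt\lambda]=-(\Psi_1\chi+\chi\Psi_1).
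\]
Together they give $\nabla'\wt\lambda-\wt\lambda\nabla=-(\Psi_1\wh d+\wh d'\Psi_1)$.
\end{proof}

\section{Comparison with sutured instanton homology}\label{sec:khi}

Since $g(1)=0$, the operator $\sfA$ induces an endomorphism $\sfA_*$ of $\wt I(Y,K;\C)$, the homology of $\wt C$ at $t=1$. This is also the operator that $\nabla$ induces on the homology of $\wh C/(x,t-1)$.

Let $Z$ be the union of the knot exterior and $F\times S^1$, where $F$ is a once-punctured torus and $\partial F$ is glued to the longitude. Put $\bar\Sigma=\Sigma\cup F$. Recall from \cite[\S2]{KMalex} that the point class has eigenvalues $\pm2$ on the $\Z/8$-graded group $I_*(Z)_w$. The group $\KHI(Y,K)$ is its generalized $2$-eigenspace, and $\KHI(Y,K,j)$ is the generalized $2j$-eigenspace of $\mu(\bar\Sigma)$ in $\KHI(Y,K)$.

\begin{prop}\label{prop:khi}
There is an isomorphism $\wt I(Y,K;\C)\cong\KHI(Y,K)$, homogeneous for the mod $2$ gradings, which carries $\sfA_*$ to $\mu(\bar\Sigma)$.
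\end{prop}

We pass through the group $I^\natural(Y,K)$, and follow the operator through two known isomorphisms.

\subsection{The connected sum with the Hopf link}

Let $H=H_1\cup H_2$ be the Hopf link with the arc $\omega$, and let $\alpha'$ be its unique critical point. The complex $C^\natural$ is the Floer complex of $K\#H$, here with coefficients in $\C$. Let $\Sigma^\natural$ be a Seifert surface for the component $K\#H_1$ which meets $H_2$ once.

The arc $\omega$ has one endpoint on this component. So along it, $\bG$ reduces to a non-orientable $2$-plane bundle \cite[\S\S2, 4]{KMunknot}. Families of such bundles over a circle are classified by a space with homotopy groups $\pi_i=H^{2-i}(S^1;\Z^{\rm tw})$. This space is rationally a point, so \S\ref{sec:slant} defines $\mu(\Sigma^\natural)$.

Choose a circle bundle $Q^\natural$ with Euler class $\pm N\mu(\Sigma^\natural)$, with the sign of Lemma \ref{lem:bundle}(ii). The construction of Section \ref{sec:conn}, with $S^1_c$ in place of $\cH$, gives elements $e^\natural_{\zeta\zeta'}\in\Lambda(\kappa)$ and a differential $D^\natural=d+\kappa\mu^\natural$ on $\Lambda(\kappa)\otimes C^\natural$. Up to a universal sign, $\mu^\natural$ is the usual operator of the class $\mu(\Sigma^\natural)$, described by holonomy instead of divisors \cite[\S7.3.2]{Don}.

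\begin{lemma}\label{lem:natural}
The isomorphism $\wt I(Y,K;\C)\cong I^\natural(Y,K;\C)$ of \cite[\S8.2]{DS1} carries $\sfA_*$ to $\mu^\natural$.
\end{lemma}

\begin{proof}
The isomorphism is induced by the connected sum cobordism $W$ from $(Y,K)\sqcup(S^3,H)$ to $(Y,K\#H)$. Its singular set contains a pair of pants $\Pi$, and $\Pi$ contains an arc $\gamma^\#$ joining the two incoming basepoints. Up to signs, the chain map $\lambda$ of \cite[\S6.3.1]{DS1} has three components. On $\chi\alpha$ and on $\theta$ it counts isolated instantons. On $\alpha$ it takes the degree of the holonomy along $\gamma^\#$ over $1$-dimensional moduli spaces. As in Lemma \ref{lem:same}, we may use the unmodified holonomy.

Let $X$ be the configuration space of $W$, with a cylindrical end attached at the Hopf link and with limit $\alpha'$ there. Parallel transport along $\gamma^\#$ of a fixed frame for $\alpha'$ gives a map $X\to\sB^{\rm fr}$. We claim that
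\begin{equation}\label{classes}
\mu(\Sigma)=\mu(\Sigma^\natural)\in H^2(X;\Q).
\end{equation}
Let $D_0$ be a disk bounded by $H_1$ at infinity, over which the family is constant. Families of $2$-plane bundles on $\Pi$ that are fixed over $H_1$ are classified by a space $X_0$ with $\pi_i=H^{2-i}(\Pi,H_1;\Z^{\rm tw})$. The pair $(\Pi,H_1)$ has a single relative cell up to homotopy, of dimension $1$. So $X_0$ is a circle. The family over $\Pi\cup D_0$, together with the frame at $p$, is pulled back from $X_0$. Hence $\mu(\Pi\cup D_0)=0$. The closed surface $\Sigma\cup\Pi\cup D_0\cup-\Sigma^\natural$ is null-homologous, since $H_2(W)=0$. Now \eqref{classes} follows by additivity.

After increasing $N$, we may thus identify the pull-backs of $Q$ and $Q^\natural$ to $X$. Let $A$ be an instanton with limits $\alpha$, $\alpha'$ and $\zeta$. If $\alpha=\theta$, we include an identification of that limit with $B_\theta$. Transport $\tilde\alpha$ forward along the incoming end to a point $z\in\cP$. Transport the chosen point of $Q^\natural$ over $\zeta$ backward along the outgoing end. Under our identification this gives an orbit $\langle t\rangle z_0$ in the same fiber of $\cP$. The equation $z=\Theta(A)z_0$ defines
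\[
\Theta(A)\in\cH/\langle t\rangle .
\]
This map is multiplicative at both ends, and its $S^1_h$-coordinate is the holonomy along $\gamma^\#$.

Moduli spaces of dimension at most $3$ have no bubbling. They also have no breaking at the Hopf link, where indices are multiples of $4$. Straightening gives elements $f_{\alpha\zeta}\in\bA/\bA(t-1)$, with $\chi f_{\theta\zeta}=0$, which satisfy \eqref{cobfaces} with $e'=e^\natural$.

The module $\bA/\bA(t-1)$ has basis $1,\chi,\kappa,\chi\kappa$. Define an odd map $\pi$ from it to $\Lambda(\kappa)$ by
\[
\pi(1)=\pi(\kappa)=0,\qquad\pi(\chi)=1,\qquad\pi(\chi\kappa)=\kappa .
\]
It is linear for right multiplication by $\Lambda(\kappa)$, and $\pi(tb)=\pi(b)$ by \eqref{alg}. Therefore
\[
\Psi(a\alpha)=\sum_\zeta\pi(af_{\alpha\zeta})\,\zeta
\]
defines a map $\sfN/(t-1)\sfN\to\Lambda(\kappa)\otimes C^\natural$. It anticommutes with $\kappa$, and \eqref{cobfaces} gives $\Psi D=-D^\natural\Psi$. Its reduction modulo $\kappa$ has exactly the three components listed above. So $\Psi=\lambda+\kappa\Psi_1$ on $\wt C$. The $\kappa$-component of $\Psi D=-D^\natural\Psi$ is
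\[
\lambda\sfA-\mu^\natural\lambda=\Psi_1\wt d-d\Psi_1 .
\]
The right side induces zero on homology.
\end{proof}

\subsection{Excision}

\begin{proof}[Proof of Proposition \ref{prop:khi}]
We recall the proof of \cite[Proposition 1.4]{KMunknot}, given in \S5 of that paper, which applies in any $Y$. Cut $(Y,K\#H)$ along the tori around its two components. Reglue so that the longitude of the first is matched with the meridian of the second. The result is $Z\sqcup(S^3,H)$. The excision cobordism induces an isomorphism
\[
I^\natural(Y,K;\C)\cong V\otimes I^\omega(S^3,H;\C).
\]
The second factor is $1$-dimensional. The first factor $V$ is the quotient of $I_*(Z)_w$ by an involution of degree $4$, and so has half its dimension.

The tori cut $\Sigma^\natural$ into an annulus, a disk and a remaining piece. After regluing, the annulus and the disk form $D_0$, and the remaining piece closes up to $\bar\Sigma$. So in the cobordism, $\Sigma^\natural$ is homologous to $\bar\Sigma\cup D_0$, modulo the singular annulus joining their boundaries. The family over that annulus is pulled back from a rational point. Hence $\mu(\Sigma^\natural)=\mu(\bar\Sigma)+\mu(D_0)$. The operator $\mu(D_0)$ vanishes for degree reasons, so the isomorphism carries $\mu^\natural$ to $\pm\mu(\bar\Sigma)$.

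The cobordism is connected. So the point class acts on $V$ by the scalar through which it acts for the Hopf link, and this scalar does not depend on $(Y,K)$. Multiplication by $e^{2\pi im/8}$ in degree $m$ exchanges the two generalized eigenspaces of the point class in $I_*(Z)_w$, and multiplies $\mu(\bar\Sigma)$ by $\pm i$. Counting dimensions, we see that $V$ is isomorphic to one of these eigenspaces. With Lemma \ref{lem:natural}, this shows that $\sfA_*$ is conjugate to $c\,\mu(\bar\Sigma)$ on $\KHI(Y,K)$, for a universal constant $c$.

To find $c$, take the right-handed trefoil. By \cite[\S9.2.3]{DS1}, $\wt C$ has generators $\alpha,\chi\alpha,\theta$ in degrees $1,2,0$, and $\wt d\alpha=(t-t^{-1})\theta$. The degree of $\sfA$ and Proposition \ref{prop:A} force
\[
\sfA\alpha=0,\qquad\sfA(\chi\alpha)=(t+t^{-1})\theta,\qquad\sfA\theta=2\chi\alpha .
\]
At $t=1$ the eigenvalues are $0$ and $\pm2$. These are also the eigenvalues of $\mu(\bar\Sigma)$, so $c=\pm1$. Finally, multiplication by $i^m$ in degree $m$ conjugates $\mu(\bar\Sigma)$ to its negative on $\KHI(Y,K)$.
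\end{proof}

\section{The Alexander grading}\label{sec:grading}

We return to $R=\C[T^{\pm1}]$, with $t\partial_t=\frac12T\partial_T$. A direct calculation gives $\xi(u_\pm)=\pm(T+T^{-1})u_\pm$, which is \eqref{euler}. Let $\fm=(u_+,u_-)\subset\cO$. A free complex over $\cO$ is \emph{minimal} if its differential vanishes modulo $\fm$. A homotopy equivalence between finitely generated minimal complexes is an isomorphism.

\begin{proof}[Proof of Theorem \ref{thm:grading}]
As $\cO$ is local, $\wh C\otimes\cO$ is the direct sum of a minimal complex $(\sfM,\partial)$ and a contractible complex. We have $\sfM/\fm\sfM=\wt I(Y,K;\C)$. Restrict $(T+T^{-1})^{-1}\nabla$ to $\sfM$ and project back to $\sfM$. This gives an even connection $\nabla_{\sfM}$ over $\sfE$ which commutes with $\partial$. It induces $\frac12\sfA_*$ on $\sfM/\fm\sfM$.

The operator $\nabla_{\sfM}$ acts on each finite-dimensional space $\sfM/\fm^k\sfM$, and the decompositions into generalized eigenspaces are compatible as $k$ varies. Say that an element of $\sfM$ has \emph{weight} $j$ if all its images lie in the generalized $j$-eigenspaces. The differential preserves weights. Multiplication by $u_\pm$ shifts weights by $\pm1$, because
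\[
(\nabla_{\sfM}-j\mp1)\,u_\pm=u_\pm(\nabla_{\sfM}-j).
\]
By Proposition \ref{prop:khi}, the weight $j$ part of $\sfM/\fm\sfM$ is $\KHI(Y,K,j)$. Lift bases of these spaces to elements of $\sfM$ of the same weight and parity. By Nakayama's lemma the lifts form a basis of $\sfM$. This gives the asserted graded complex.

Now let $f:\sfM\to\sfM'$ be induced by a homology concordance. The operator $\mathcal L(f)=\nabla_{\sfM'}f-f\nabla_{\sfM}$ is a connection on the complex ${\rm Hom}_\cO(\sfM,\sfM')$. By Theorem \ref{thm:conn}, $\mathcal L(f)$ is a boundary. Let $\pi_0$ be the projection of this complex to weight $0$. It is a chain map, and $\mathcal L$ is invertible on its kernel, as one checks modulo each $\fm^k$. Therefore
\[
f-\pi_0f=\mathcal L^{-1}(1-\pi_0)\mathcal L(f)
\]
is a boundary. So $f$ is homotopic to the graded map $\pi_0f$. Apply this to a product cobordism with different auxiliary choices at its two ends. Then $\pi_0f$ is a homotopy equivalence of minimal complexes, and hence a graded isomorphism.
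\end{proof}

\section{Computations}\label{sec:comp}

Let $K\subset S^3$ be a knot with $I_*(K;\C)$ supported in odd degrees. Positive torus knots have this property \cite[\S9.5]{DS1}. The Euler characteristic of $I_*(K)$ is $\sigma(K)/2$, so $I_*(K;\C)$ has dimension $n=-\sigma(K)/2$.

\subsection{The equivariant homology is an invariant ideal}

We use two results of \cite{DS2}, for coefficients in a field in which $T^4\neq1$. The Fr\o yshov invariant of $K$ is $n$ \cite[Theorem 7]{DS2}. The $\cS$-complex of $K$ is homotopy equivalent to that of $T_{2,2n+1}$ \cite[Theorem 10]{DS2}.

\begin{lemma}\label{lem:ideal}
The module $\wh I(K;\Delta)$ lies in even degrees and is isomorphic to a unique ideal $\fa\subset R[x]$ of finite codimension. This ideal is preserved by $\xi$ and by $\varsigma$. Its zeros lie in the set $\{x=0,\ T^4=1\}$.
\end{lemma}

\begin{proof}
For every $T_0\in\C^*$, the homology of $C$ at $T=T_0$ lies in odd degrees. For $T_0^4=1$ this follows from the hypothesis and \eqref{sym}. For the other values it follows from the second result just quoted. By the universal coefficient theorem, $H(C)$ is free of rank $n$ over $R$ and lies in odd degrees. The small model of \cite[\S4.3]{DS1} then gives an exact sequence of $R$-modules
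\begin{equation}\label{small}
0\longrightarrow R[x]\longrightarrow\wh I(K;\Delta)\longrightarrow H_{*-1}(C)\longrightarrow0 .
\end{equation}
It also gives an $R[x]$-linear map $\mathfrak i_*:\wh I(K;\Delta)\to R[\![x^{-1},x]$ that is the identity on $R[x]$.

Over the fraction field of $R$ the Fr\o yshov invariant is $n$. So over that field the image of $\mathfrak i_*$ contains elements of degrees $-1,\dots,-n$. By \eqref{small}, $\mathfrak i_*$ is injective over the fraction field. It is then injective over $R$, because $\wh I(K;\Delta)$ is $R$-free. Thus $\wh I(K;\Delta)$ is a torsion-free $R[x]$-module of rank one.

Since $R[x]$ is a two-dimensional unique factorization domain, such a module is isomorphic to a unique ideal $\fa$ of finite codimension. Uniqueness gives $\varsigma(\fa)=\fa$. The difference $\nabla-\xi:\fa\to R[x]$ is $R[x]$-linear. It is therefore multiplication by a rational function $\phi$ with $\phi\fa\subset R[x]$. Finite codimension forces $\phi\in R[x]$, and hence $\xi(\fa)\subset\fa$. In characteristic zero, a derivation that preserves an ideal preserves its minimal primes. So $\xi$ vanishes at every zero of $\fa$.
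\end{proof}

\subsection{The staircase}

\begin{proof}[Proof of Theorem \ref{thm:torus}]
The ideal $\fa\cO$ has finite codimension and is preserved by $\sfE$. It is therefore generated by eigenvectors of $\sfE$. An eigenvector is a monomial times a power series in $u_+u_-$, and so is a monomial times a unit. Thus $\fa\cO$ has minimal generators $u_+^{a_i}u_-^{b_i}$, for some integers
\[
a_0>\dots>a_k=0,\qquad0=b_0<\dots<b_k .
\]
Its minimal resolution $F_1\to F_0$ has one relation for each pair of consecutive generators, at the monomial $u_+^{a_{i-1}}u_-^{b_i}$.

The homology of $\sfM$ is $\fa\cO$, in even degree. So there is a quasi-isomorphism from $F_1\to F_0$ to $\sfM$. Its cone is an acyclic $\Z/2$-graded free complex over a regular ring, and is therefore contractible. Both complexes are minimal, so they are isomorphic.

As in Lemma \ref{lem:ideal}, $\nabla_{\sfM}$ induces a connection $\sfE+\phi$ on $\fa\cO$, with $\phi\in\cO$. This connection has an evident lift to the monomial resolution. Any two lifts differ by a null-homotopic $\cO$-linear map, and so agree modulo $\fm$. Hence the eigenvalues of $\nabla_{\sfM}$ on $\sfM/\fm\sfM$ are obtained by adding $\phi(0)$ to the numbers
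\begin{equation}\label{weights}
a_0-b_0>a_0-b_1>a_1-b_1>\dots>a_{k-1}-b_k>a_k-b_k .
\end{equation}
Each has multiplicity one, and their parities in $\sfM$ alternate.

By Theorem \ref{thm:grading}, these eigenvalues are the Alexander gradings in which $\KHI(K)$ is non-zero, and $\KHI(K)$ has dimension one in each of them. The graded Euler characteristic of $\KHI(K)$ is $\pm\Delta_K$ \cite[Theorem 1.1]{KMalex}. So $\Delta_K$ has the form \eqref{alex}, and its exponents are these eigenvalues. The successive differences in \eqref{weights} now give \eqref{steps}. Therefore $\fa\cO=\fb_K(u_+,u_-)\cO$.

The symmetry of $\Delta_K$ gives $\phi(0)=0$. Thus the graded complex $\sfM$ and the staircase are both graded minimal resolutions of $\fa\cO$ with the same grading, and so are isomorphic as graded complexes. The top summand of $\KHI(K)$ lies in the grading given by the genus \cite{KMsut}. It has dimension one, so $K$ is fibered \cite[\S4]{KMalex}.

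Finally, put $\fa'=\fb_K(u_+,u_-)\,\fb_K(w_+,w_-)$. We have
\[
\varsigma(u_\pm)=-iw_\mp,\qquad\varsigma(w_\pm)=-iu_\mp ,
\]
so $\fa'$ is preserved by $\varsigma$. Both $\fa$ and $\fa'$ have all their zeros in $\{x=0,\ T^4=1\}$, which is one orbit of $\varsigma$. They agree at $T=1$, where $w_\pm$ are units. Hence $\fa=\fa'$.
\end{proof}

\subsection{The concordance ideals}

\begin{proof}[Proof of Corollary \ref{cor:J}]
Let $P\in\fa$ correspond to $1\in R[x]$ in \eqref{small}. The module $R[x]/(P)$ is finite of rank $n$ over $R$. After multiplying by a unit, $P$ is therefore monic of degree $n$, and the image of $\mathfrak i_*$ is $P^{-1}\fa$. By definition, $J_i$ consists of the coefficients of $x^{-i}$ in the elements of this image of degree at most $-i$. Put $e=n-i$. Then $J_i$ consists of the coefficients of $x^e$ in the elements of $\fa$ of degree at most $e$ in $x$. In particular $J_i=0$ if $e<0$.

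Suppose $e\geq0$. Forming $J_i$ commutes with flat base change of $R$. Away from $T^4=1$ it is the unit ideal. By \eqref{sym} it remains to compute it over $\C[\![y]\!]$, where $y=T-T^{-1}$. There $\fa$ becomes the ideal $\fb_K(x+2y,x-2y)$, which is homogeneous in $x$ and $y$.

The part of this ideal of degree $d$ is spanned by $m=d+1-\mathsf h(d)$ distinct monomials in $u_\pm$. By the Vandermonde determinant, the non-zero combinations of these monomials vanish along $u_+=u_-$ to exactly the orders $0,1,\dots,m-1$. That line is $y=0$. So the ideal contains a form of degree $e+j$ with leading term $y^jx^e$ if and only if $j\leq e+j-\mathsf h(e+j)$. This is the stated condition.
\end{proof}

\begin{remark}
For a torus knot, the proof also recovers the $\cS$-complex. We have $d=0$ and $\delta_2=0$, and $C$ is the module of elements of $\fa$ of degree less than $n$ in $x$. The map $\delta_1$ takes the coefficient of $x^{n-1}$, and $v(a)=xa-\delta_1(a)P$. Another monic choice $P'\in\fa$ of the same $\Z/4$-degree changes $v$ by $(P-P')\delta_1$. This gives an isomorphic $\cS$-complex, by a morphism with $\Delta_2(1)=\pm(P-P')$. $\diamond$
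\end{remark}

\end{document}
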